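\documentclass[11pt,oneside,a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{paralist}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\A}{\mathscr{A}}
\newcommand{\E}{\mathscr{E}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\N}{\mathscr{N}}
\newcommand{\Mr}{\mathscr{M}^{\mathrm{reg}}}
\newcommand{\Mb}{\overline{\mathscr{M}}}
\newcommand{\su}{\mathfrak{su}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title{\bfseries On the metric completion of instanton moduli spaces \\ over projective manifolds}
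\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent We consider the moduli space of Hermitian--Yang--Mills connections over a projective manifold with a Hodge metric, and construct a potential for the $L^2$-metric near each point of its Uhlenbeck compactification. The energy of a holomorphic disc is then a boundary term, which we control even when the connections bubble or become reducible. It follows that each component of the smooth locus has finite volume and diameter, and that its metric completion is the normalisation of its Uhlenbeck closure. In complex dimension two, this proves a conjecture of Groisser--Parker and Donaldson for all Hodge metrics and for vector bundles of any rank.
\end{abstract}

\section{Introduction and motivation} \label{section:intro}

This paper determines the metric completion of the moduli spaces of instantons over a projective manifold, in any dimension. We show that every degeneration of instantons occurs at finite distance for the $L^2$-metric, and that the completion is the normalisation of the Uhlenbeck compactification (Theorem \ref{thm:main}). We first describe these objects and the history of the problem, and then the method.

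Let $X$ be a connected projective manifold of complex dimension $n \geq 2$, and let $\omega$ be a \emph{Hodge metric}, that is, a K\"ahler metric with rational cohomology class. We write $\Theta = \omega^{n-1}/(n-1)!$. Let $E$ be a Hermitian vector bundle of rank $k \geq 2$. A unitary connection $A$ is \emph{Hermitian--Yang--Mills} (HYM) if its curvature $F_A$ has type $(1,1)$ and $\Lambda_\omega F_A$ is a constant multiple of the identity. We fix such a connection on $\det E$, and denote by $\A$ the affine space of unitary connections on $E$ inducing it. When $n = 2$, a connection in $\A$ is HYM exactly when the trace-free part of its curvature is anti-self-dual. In any dimension, HYM connections solve the Yang--Mills equation and satisfy
\begin{equation} \label{eq:density}
    \tr(F_A \wedge F_A) \wedge \frac{\omega^{n-2}}{(n-2)!} = \left( |F_A|^2 - |\Lambda_\omega F_A|^2 \right) \frac{\omega^n}{n!},
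\end{equation}
so that $\|F_A\|_{L^2}$ does not depend on $A$.

The space $\A$ is a flat K\"ahler manifold for the $L^2$-metric. Its complex structure and K\"ahler form are
\begin{equation*}
    I a = i a^{0,1} - i a^{1,0}, \qquad \Omega(a,a') = - \int_X \tr(a \wedge a') \wedge \Theta, \qquad a, a' \in \Omega^1(\su(E)).
\end{equation*}
Let $\M$ be the space of irreducible HYM connections in $\A$ modulo gauge equivalence. By the Donaldson--Uhlenbeck--Yau theorem \cite{Don85,Don87,UY}, it is a moduli space of slope-stable holomorphic bundles. We give it the reduced structure and denote by $\Mr$ its smooth locus. Locally $\Mr$ lifts to smooth families of HYM connections, and $T_{[A]}\Mr$ is an $I$-invariant space of $1$-forms $a$ such that $a^{0,1}$ is $\bar\partial_A$-harmonic. We call these forms \emph{horizontal}. Their $L^2$-norm defines a K\"ahler metric on $\Mr$, the \emph{$L^2$-metric}. Its K\"ahler form is the pull-back of $\Omega$ by any local lift, and is still denoted by $\Omega$ (see \cite[Ch.~VII]{Kob}).

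Sequences in $\M$ may bubble or become reducible. Adding their limits gives the \emph{Uhlenbeck compactification} $\Mb$, in which $\M$ is dense. We will use the following properties, established by Greb--Sibley--Toma--Wentworth \cite{GSTW}. They build on work of Li \cite{Li} and Morgan \cite{Mor} for surfaces, and of Bando--Siu \cite{BaSi} and Tian \cite{Tian} in higher dimensions.
\begin{enumerate}
    \item[(U1)] $\Mb$ is a compact reduced complex space, in which $\Mr$ is a dense open subset with analytic complement.
    \item[(U2)] A point $p \in \Mb$ determines an analytic set $S_p \subset X$ of codimension at least $2$, a Hermitian bundle $E_p$ with a HYM connection $A_p$ over $X \setminus S_p$, and a current $T_p$ of degree $4$, which records the bubbling cycle. The holomorphic bundle $(E_p,\bar\partial_{A_p})$ extends to a slope-polystable reflexive sheaf on $X$. If $T_p = T_q$, and $A_p$ and $A_q$ are unitarily isomorphic outside $S_p \cup S_q$, then $p = q$.
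    \item[(U3)] If $[A_j] \in \M$ converges to $p$, then $\tr(F_{A_j} \wedge F_{A_j}) \to T_p$ as currents. Along a subsequence, $A_j$ converges smoothly to $A_p$ on compact subsets of $X \setminus S_p$, after unitary identifications of $E$ with $E_p$.
\end{enumerate}

Groisser--Parker \cite{GP87,GP89} and Donaldson \cite{Don89} conjectured that the moduli spaces of anti-self-dual connections over a closed Riemannian $4$-manifold have finite volume and diameter for the $L^2$-metric. The companion problem is to identify their completion with the Uhlenbeck compactification \cite{Don89}. Groisser and Parker treated instantons of charge one over simply connected definite manifolds. The most general result that we know is due to Feehan \cite{Fee} (see also \cite{Peng}). He proved the conjecture for a \emph{generic} metric on a simply connected manifold, when the group is $SU(2)$ or $SO(3)$ and $b^+ = 0$, or when the group is $SO(3)$ and $w_2 \neq 0$. These hypotheses make the gluing theory of the ends unobstructed. They leave open the case of algebraic surfaces, where $b^+ \geq 1$ and a K\"ahler metric cannot be assumed to be generic. When $n \geq 3$, no general description of the ends by gluing is available.

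In the algebraic setting, the extension of $\Omega$ over the boundary was studied by Tyurin \cite{Tyu}, and Biswas--Schumacher \cite{BiSc} showed that it extends as a closed positive current along degenerating families. The finiteness of the volume is close to their results, and our main contribution concerns distances. These are not controlled by a positive extension, even one with continuous potentials. For example, the function $1/\log\log(1/|w|)$ is continuous and subharmonic near $0 \in \C$, but the origin is at infinite distance for the metric that it defines.

Our starting point is an idea of Langlais \cite{Lan}, who proved that certain $G_2$-moduli spaces are incomplete without differentiating the solutions of a gluing problem. He used a potential for the $L^2$-metric to write the energy of a path in terms of boundary values and periods, bounded those by soft geometric arguments, and recovered the length by the Cauchy--Schwarz inequality. We apply this scheme to the radii of a holomorphic disc in $\Mb$. In Sect.~\ref{section:energy} we construct a potential and express their total energy as a boundary term. The radii are naturally parametrised by an infinite interval, so we need this term to decay. In Sect.~\ref{section:loops} we show that it is $O(L^{1+\varepsilon})$ for a boundary of length $L$, by studying the integrals of a closed $3$-form on $X$ over small cubes. In Sect.~\ref{section:completion} we deduce the distance estimate and identify the completion. The case of an arbitrary Riemannian metric on a $4$-manifold is not covered by this method.

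\section{The energy of discs in the moduli space} \label{section:energy}

We use the convention $d^c = i(\bar\partial - \partial)$, so that $d^c u = - du \circ I$ for a function $u$. Let us fix a point $p \in \Mb$. The potential near $p$ will be the sum of a term computed on a curve and a moment of the density $\tr(F_A \wedge F_A)$. This decomposition is modelled on Donaldson's use of restriction to divisors and of determinants in \cite{Don85,Don87}. On $\mathbb{R}^4$, a moment of the same density was used as a potential by Maciocia \cite{Mac}.

By (U2) and the Mehta--Ramanathan theorem \cite{MR}, a general complete intersection curve $\Sigma \subset X$ of large degree avoids $S_p$, and $E_p|_\Sigma$ is semistable. There is a constant $\kappa > 0$ such that $\Theta - \kappa \delta_\Sigma$ is exact, where $\delta_\Sigma$ is the current of integration. Solving the $dd^c$-equation with the Green operator, we obtain a real current $G$ of type $(n-2,n-2)$, smooth outside $\Sigma$, such that
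\begin{equation} \label{eq:green}
    d\Gamma = \Theta - \kappa \delta_\Sigma, \qquad \text{where} \quad \Gamma = d^c G .
\end{equation}
We also fix a smooth function $\chi$, equal to $1$ near $\Sigma$ and compactly supported in $X \setminus S_p$.

A theorem of Faltings \cite{Fal} states that a bundle $W$ on a curve is semistable if and only if $H^0(W \otimes V) = H^1(W \otimes V) = 0$ for some nonzero bundle $V$. Choose such a $V$ for $W = E_p|_\Sigma$, together with a Hermitian metric. For a unitary connection $B$ on $E|_\Sigma$, let $D_B$ be the induced Cauchy--Riemann operator on $E|_\Sigma \otimes V$. The set $\mathscr{O}$ of connections for which $D_B$ is invertible is gauge-invariant and open in the $C^0$-topology. By Quillen's theorem \cite{Qui}, minus the logarithm of the zeta-regularised determinant of $D_B^* D_B$ is smooth on $\mathscr{O}$ for the $C^\infty$-topology, and is a potential for a positive multiple of the flat K\"ahler form. Hence there is a constant $c > 0$ such that
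\begin{equation*}
    K(B) = - c \log \det(D_B^* D_B) \quad \text{satisfies} \quad dd^c K (a,a') = - \int_\Sigma \tr(a \wedge a') .
\end{equation*}
The function $K$ is invariant under unitary isomorphisms. For $A \in \A$ with $A|_\Sigma \in \mathscr{O}$, we define
\begin{equation*}
    \F(A) = \kappa K(A|_\Sigma) + \frac{1}{2} \int_X G \wedge \tr(F_A \wedge F_A),
\end{equation*}
and we introduce on the same open subset of $\A$ the $1$-form
\begin{equation} \label{eq:eta}
    \eta_A(a) = \kappa \, d^c K(a|_\Sigma) - \int_X \Gamma \wedge \tr(a \wedge F_A) .
\end{equation}

Let $[A_j] \in \M$ converge to $p$. By (U3), $A_j|_\Sigma \in \mathscr{O}$ for large $j$, and $\F(A_j)$ has a limit which only depends on $p$. Indeed, smooth convergence takes care of $K$ and of $\chi G$, and convergence of currents takes care of the smooth form $(1-\chi)G$. Using (U3) again, we can fix an open neighbourhood $U$ of $p$ in $\Mb$ and constants $C, \delta > 0$ such that for all $[A] \in U \cap \M$:
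\begin{enumerate}[(a)]
    \item $|\F(A)| \leq C$;
    \item $|F_A| \leq C$ on a fixed neighbourhood of $\supp \chi$;
    \item the $C^0$-ball of radius $\delta$ about $A|_\Sigma$ is contained in $\mathscr{O}$.
\end{enumerate}
From now on, $C$ denotes a constant which may change from line to line and only depends on $(X,\omega,E)$ and on these choices.

\begin{prop} \label{prop:potential}
    The function $\F$ satisfies $dd^c \F = \Omega$ on $U \cap \Mr$. Moreover, $\eta_A(d_A \xi) = 0$ whenever $A$ is HYM and $\xi \in \Omega^0(\su(E))$, and $d^c \F$ is the pull-back of $\eta$ by any local lift.
\end{prop}

\begin{proof}
    We first claim that for $B \in \mathscr{O}$ and any section $\xi$ of $\su(E|_\Sigma)$, the quantity
    \begin{equation*}
        m(B,\xi) = d^c K(d_B \xi) + \int_\Sigma \tr(\xi F_B)
    \end{equation*}
    vanishes. As $d^c K$ is gauge-invariant, Cartan's formula shows that the derivative of the first term in the direction $a$ is $\int_\Sigma \tr(d_B \xi \wedge a) = - \int_\Sigma \tr(\xi \, d_B a)$. Thus $m$ is locally constant in $B$. Since $m(g^* B, g^{-1} \xi g) = m(B,\xi)$ for any gauge transformation $g$, it follows that $m(B,\cdot)$ vanishes on brackets. By a partition of unity, every section of $\su(E|_\Sigma)$ is a finite sum of brackets, which proves the claim.

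    Now we use the identities
    \begin{equation*}
        \tr(d_A \xi \wedge F_A) = d \tr(\xi F_A), \qquad \tr(a' \wedge d_A a) - \tr(a \wedge d_A a') = d \tr(a \wedge a').
    \end{equation*}
    Together with \eqref{eq:green} and the claim, they give
    \begin{align*}
        \eta_A(d_A \xi) &= - \kappa \int_\Sigma \tr(\xi F_A) - \int_X d\Gamma \wedge \tr(\xi F_A) = - \int_X \Theta \wedge \tr(\xi F_A), \\
        d\eta(a,a') &= - \kappa \int_\Sigma \tr(a \wedge a') - \int_X d\Gamma \wedge \tr(a \wedge a') = \Omega(a,a') .
    \end{align*}
    The first expression vanishes if $A$ is HYM, because $\xi$ is trace-free.

    The derivative of the second term of $\F$ in the direction $a$ is $- \int_X dG \wedge \tr(a \wedge F_A)$. When $F_A$ has type $(1,1)$, the current $\partial G$ only pairs with $a^{0,1}$ and $\bar\partial G$ only pairs with $a^{1,0}$. Hence $- d_A\F(Ia) = \eta_A(a)$. The derivative of a local lift is the sum of a horizontal form and a form $d_A \xi$, and the complex structure of $\Mr$ acts by $I$ on horizontal forms. Therefore $\eta$ pulls back to $d^c \F$, and $d\eta = \Omega$ gives $dd^c \F = \Omega$.
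\end{proof}

Let $\D_\rho \subset \C$ be the open disc of radius $\rho$, and let $f$ be a holomorphic map from a connected neighbourhood of $\overline{\D}_1$ to $U$, with $f(0) \in \Mr$. By (U1), $f$ takes values in $\Mr$ outside a discrete set, whose elements we call the \emph{punctures}. Elsewhere we set
\begin{equation*}
    v(t,\theta) = \| \partial_t f(e^{-t+i\theta}) \| = \| \partial_\theta f(e^{-t+i\theta}) \| .
\end{equation*}
The total energy of the radii of $\D_{e^{-t}}$ and the length of its boundary are
\begin{equation*}
    \E(t) = \int_0^{2\pi} \int_t^\infty v(s,\theta)^2 \, ds \, d\theta = \int_{\D_{e^{-t}}} f^* \Omega, \qquad L(t) = \int_0^{2\pi} v(t,\theta) \, d\theta .
\end{equation*}
We write $\osc(f)$ for the oscillation of $\F \circ f$ outside the punctures. It is bounded by (a).

\begin{cor} \label{cor:energy}
    For all $t > 0$ we have $t \, \E(t) \leq 2\pi \osc(f)$. If the circle $|w| = e^{-t}$ contains no puncture, then
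    \begin{equation*}
        \E(t) = \int_{|w| = e^{-t}} f^* d^c \F .
    \end{equation*}
\end{cor}

\begin{proof}
    The function $u = \F \circ f$ is bounded and subharmonic outside the punctures, so it extends subharmonically across them. The Laplacian of a bounded subharmonic function has no atoms. Thus $dd^c u = f^* \Omega$ as measures, and Stokes' theorem gives the formula. The mean of $u$ over $|w| = e^{-t}$ is a convex function of $t$ with derivative $-\E(t)/2\pi$. As $\E$ is nonincreasing, $t\, \E(t) \leq \int_0^t \E(s) \, ds \leq 2\pi \osc(f)$.
\end{proof}

The bound $\E(t) = O(1/t)$ just fails to imply that the radii have finite length. To improve it we need to estimate the boundary term.

\section{Short loops and the boundary term} \label{section:loops}

In this section, $\gamma : [0,1] \to U \cap \Mr$ is a smooth loop of length $0 < L \leq L_0$, where $L_0$ is a small constant independent of $\gamma$. We lift it to a smooth path $A_t$ of HYM connections with horizontal velocity $\dot A_t$. Then $A_1 = g^* A_0 = A_0 + g^{-1} d_{A_0} g$ for a unitary gauge transformation $g$, whose determinant is constant since $A_0, A_1 \in \A$. The function
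\begin{equation*}
    \ell(x) = \int_0^1 |\dot A_t(x)| \, dt
\end{equation*}
satisfies $\|\ell\|_{L^2} \leq L$ and $|d_{A_0} g| \leq \ell$. The connections $A_t$ may be arbitrarily concentrated, and $g$ need not be close to a scalar if $A_0$ is almost reducible. Nevertheless, $g$ has a logarithm outside a set of the size of a tube about a submanifold of real codimension $4$.

\begin{lem} \label{lem:regular}
    Let $r = L^{1/(2n)}$. There is a union $S$ of at most $C r^{4-2n}$ closed balls of radius $6r$ such that:
    \begin{enumerate}[(i)]
        \item $S$ is disjoint from $\supp \chi$.
        \item $\ell \leq C L^{1/2}$ outside $S$.
        \item There is an open arc of length $\pi/k$ in the unit circle which contains no eigenvalue of $g(x)$ for any $x \notin S$.
    \end{enumerate}
\end{lem}

\begin{proof}
    The $\epsilon$-regularity theorem for Yang--Mills connections \cite{Nak,Tian} provides $\epsilon_0 > 0$ such that, for small $r$, the bound $\int_{B(x,2r)} |F_A|^2 \leq \epsilon_0 r^{2n-4}$ implies $|F_A| \leq C r^{-2}$ on $B(x,r)$. Among the balls $B(x,3r)$ such that
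    \begin{equation} \label{eq:bad}
        \int_{B(x,3r)} |F_{A_0}|^2 \geq \tfrac{1}{2} \epsilon_0 r^{2n-4},
    \end{equation}
    choose a maximal disjoint family. It has at most $C r^{4-2n}$ members. Let $S$ be the union of the concentric closed balls of radius $6r$, so that \eqref{eq:bad} fails for every $x \notin S$. By (b), the integral in \eqref{eq:bad} is $O(r^{2n})$ for $x$ near $\supp \chi$, which gives (i).

    Let $x \notin S$, and let $\psi$ be a cut-off function equal to $1$ on $B(x,2r)$ and supported in $B(x,3r)$, with $|d\psi| \leq C/r$. We have
    \begin{equation} \label{eq:transgression}
        \partial_t \tr(F_{A_t} \wedge F_{A_t}) = 2 \, d \tr(\dot A_t \wedge F_{A_t}) .
    \end{equation}
    By \eqref{eq:density} and an integration by parts, $\int \psi |F_{A_t}|^2$ varies by at most $CL/r = C r^{2n-1}$ along the path. If $L_0$ is small, it follows that $|F_{A_t}| \leq C r^{-2}$ on $B(x,r)$ for all $t$. Since $\dot A_t^{0,1}$ is harmonic, the Weitzenb\"ock formula gives $d^*d |\dot A_t|^2 \leq C r^{-2} |\dot A_t|^2$ on this ball. The mean value inequality yields $|\dot A_t| \leq C r^{-n} \|\dot A_t\|_{L^2}$ on $B(x,r/2)$. Hence $\ell \leq C r^{-n} L = C L^{1/2}$ on $B(x,r/2)$, which proves (ii).

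    For $1 \leq j \leq k$, the function $h_j = \tr(g^j)$ satisfies $|dh_j| \leq C\ell$. If $\bar h_j$ is its mean over $X$, the Poincar\'e inequality gives $\|h_j - \bar h_j\|_{L^2} \leq CL$. Averaging over $B(x,r/2)$ and using the bound for $\ell$ on that ball, we obtain $|h_j(x) - \bar h_j| \leq C L^{1/2}$ for all $x \notin S$. The spectrum of a unitary matrix is a uniformly continuous function of the traces of its first $k$ powers. Thus for small $L_0$, the spectra of $g$ at any two points outside $S$ are within $\pi/(2k)$ of each other. Each of them misses an open arc of length $2\pi/k$, and (iii) follows.
\end{proof}

Multiplying $g$ by a constant scalar does not change $A_1$, so we may assume that the arc is centred at $-1$. Let $\Xi : U(k) \to \mathfrak{u}(k)$ be the principal logarithm multiplied by a fixed conjugation-invariant cut-off function. We choose the cut-off so that $\Xi$ is smooth, and agrees with the logarithm on matrices with no eigenvalue in the arc. Let $\xi$ be the trace-free part of $\Xi(g)$. We prolong the path by
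\begin{equation*}
    A_{1+s} = (g e^{-s\xi})^* A_0, \qquad s \in [0,1].
\end{equation*}
Writing $a_t = A_t - A_0$, we define a $3$-form and a $2$-form on $X$ by
\begin{equation*}
    H = \int_0^2 \tr(\dot A_t \wedge F_{A_t}) \, dt, \qquad \beta = \frac{1}{2} \int_0^2 \tr(a_t \wedge \dot a_t) \, dt .
\end{equation*}

\begin{lem} \label{lem:closing}
    We have $|a_t| \leq C\ell$ for $t \in [0,2]$, $\|H\|_{L^1} \leq CL$ and $\|\beta\|_{L^1} \leq CL^2$. The form $H$ is closed on $X$. Outside $S$ we have $A_2 = A_0$ and $H = d\beta$.
\end{lem}

\begin{proof}
    As $\Xi$ is smooth and equivariant, $|\xi| \leq C$ and $|d_{A_0} \xi| \leq C |d_{A_0} g| \leq C\ell$. Hence $|a_{1+s}| \leq C\ell$, and $\dot A_{1+s} = - d_{A_{1+s}} \xi$ is also bounded by $C\ell$. Thus $\int_0^2 |\dot A_t| \, dt \leq C\ell$ and $\int_0^2 \|\dot A_t\|_{L^2} \, dt \leq CL$. Since $\|F_{A_t}\|_{L^2}$ is constant, the three estimates follow. The connections $A_0$ and $A_2$ are gauge equivalent, so $dH = 0$ by \eqref{eq:transgression}.

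    Outside $S$, the transformation $g e^{-\xi}$ is a scalar whose $k$-th power is the constant $\det g$. It is therefore locally constant, and $a_2 = 0$ there. Finally, expanding $F_{A_t} = F_{A_0} + d_{A_0} a_t + a_t \wedge a_t$ gives the Chern--Simons identity
    \begin{equation*}
        \tr(\dot A_t \wedge F_{A_t}) = \partial_t \tr \left( a_t \wedge F_{A_0} + \tfrac{1}{2} a_t \wedge d_{A_0} a_t + \tfrac{1}{3} a_t \wedge a_t \wedge a_t \right) + \tfrac{1}{2} \, d \tr(a_t \wedge \dot a_t) .
    \end{equation*}
    Integrating over $[0,2]$ yields $H = d\beta$ outside $S$.
\end{proof}

The form $H$ may carry a mass of order $L$ inside $S$. However, it is closed and $S$ is thin, which forces this mass to cancel when $H$ is paired with a smooth form. We set $\varepsilon = 1/(8n^2)$.

\begin{lem} \label{lem:cubes}
    For any smooth $(2n-3)$-form $\sigma$ on $X$,
    \begin{equation*}
        \left| \int_X \sigma \wedge H \right| \leq C \|\sigma\|_{C^1} L^{1+\varepsilon} .
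    \end{equation*}
\end{lem}

\begin{proof}
    By a fixed partition of unity, we may work in a coordinate ball $B_2 \subset \mathbb{R}^{2n}$ and assume that $\sigma = \psi \, dx^4 \wedge \cdots \wedge dx^{2n}$, with $\psi$ supported in the unit ball $B_1$. We have to estimate $\int \psi H_{123} \, dx$. Let $R = L^\varepsilon$, which we may assume to be at most $1/2$, and consider the cube $Q = [0,R]^3 \times \{0\}$. For $y \in B_1$ we put
    \begin{equation*}
        \Phi(y) = \int_{y+Q} H = \int_Q H_{123}(y+z) \, dz .
    \end{equation*}
    Comparing $\psi$ with its average over the translates by $-Q$, we get
    \begin{equation} \label{eq:average}
        \left| \int \psi H_{123} \, dx \right| \leq C \|\psi\|_{C^1} \left( R \|H\|_{L^1} + R^{-3} \|\Phi\|_{L^1(B_1)} \right).
    \end{equation}

    Let $W$ be the set of $y \in B_1$ such that $y+Q$ meets $S$. Each ball of $S$ contributes a set of measure at most $C r^{2n-3}$, so $|W| \leq Cr$. For $y \notin W$, Lemma \ref{lem:closing} gives $\Phi(y) = \int_{y + \partial Q} \beta$, and hence
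    \begin{equation*}
        \int_{B_1 \setminus W} |\Phi| \leq C R^2 \|\beta\|_{L^1} \leq C R^2 L^2 .
    \end{equation*}
    On the other hand, $H$ is closed everywhere. By the formulas of Cartan and Stokes,
    \begin{equation*}
        \partial_j \Phi(y) = \int_{y + \partial Q} \partial_j \lrcorner H, \qquad 1 \leq j \leq 2n, \quad y \in B_1 .
    \end{equation*}
    Thus $\|\Phi\|_{W^{1,1}(B_1)} \leq C R^2 \|H\|_{L^1} \leq C R^2 L$. The Sobolev embedding $W^{1,1} \subset L^{2n/(2n-1)}$ and H\"older's inequality give
    \begin{equation*}
        \int_W |\Phi| \leq C |W|^{1/(2n)} R^2 L \leq C R^4 L,
    \end{equation*}
    because $r^{1/(2n)} = R^2$. The bracket in \eqref{eq:average} is therefore at most $C(RL + R^{-1}L^2) \leq C L^{1+\varepsilon}$.
\end{proof}

\begin{prop} \label{prop:loop}
    Every smooth loop $\gamma$ of length $L \leq L_0$ in $U \cap \Mr$ satisfies
    \begin{equation*}
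        \left| \int_\gamma d^c \F \right| \leq C L^{1+\varepsilon} .
    \end{equation*}
\end{prop}

\begin{proof}
    By Proposition \ref{prop:potential}, $\eta$ vanishes along the second half of the path, and $\int_\gamma d^c \F = \int_0^2 \eta(\dot A_t) \, dt$. By Lemmas \ref{lem:regular} and \ref{lem:closing}, the restrictions $A_t|_\Sigma$ form a closed loop which stays within $C L^{1/2}$ of $A_0|_\Sigma$ in the $C^0$-norm. For small $L_0$, condition (c) shows that the cone over this loop with vertex $A_0|_\Sigma$ lies in $\mathscr{O}$. Stokes' theorem on the cone gives
    \begin{equation*}
        \int_0^2 d^c K(\dot A_t|_\Sigma) \, dt = \frac{1}{2} \int_0^2 dd^c K(a_t|_\Sigma, \dot a_t|_\Sigma) \, dt = - \int_\Sigma \beta .
    \end{equation*}
    Since $H = d\beta$ near $\supp \chi$, we can write $H = d(\chi \beta) - d\chi \wedge \beta + (1-\chi) H$. By \eqref{eq:green},
    \begin{equation*}
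        \int_X \Gamma \wedge d(\chi\beta) = \int_X \chi \, \Theta \wedge \beta - \kappa \int_\Sigma \beta .
    \end{equation*}
    When we substitute these expressions into \eqref{eq:eta}, the integrals over $\Sigma$ cancel and we are left with
    \begin{equation*}
        \int_\gamma d^c \F = \int_X (\Gamma \wedge d\chi - \chi \, \Theta) \wedge \beta - \int_X (1-\chi) \Gamma \wedge H .
    \end{equation*}
    The forms paired with $\beta$ and $H$ are smooth and independent of $\gamma$. The first term is $O(L^2)$ by Lemma \ref{lem:closing}, and the second is $O(L^{1+\varepsilon})$ by Lemma \ref{lem:cubes}.
\end{proof}

\section{Finite-distance limits and the metric completion} \label{section:completion}

Corollary \ref{cor:energy} and Proposition \ref{prop:loop} combine into an isoperimetric inequality for holomorphic discs. The use of such inequalities to obtain energy decay is familiar from pseudoholomorphic curves \cite[Ch.~4]{MS} and symplectic vortices \cite{Zil}. Our exponent is smaller than the usual quadratic one, but any exponent greater than $1$ is enough to control lengths. We denote by $\dist$ the Riemannian distance on a connected component of $\Mr$.

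\begin{prop} \label{prop:distance}
    Let $f : \D_2 \to U$ be holomorphic and let $0 < |w| \leq 1/20$. If $f(0)$ and $f(w)$ belong to $\Mr$, then
    \begin{equation*}
        \dist(f(0),f(w)) \leq C \osc(f)^{1/4} \, \big| \log |w| \big|^{-\varepsilon/2} .
    \end{equation*}
\end{prop}

\begin{proof}
    For almost every $t \geq 1$ we have $\E(t) \leq C L(t)^{1+\varepsilon}$. This follows from Corollary \ref{cor:energy} and Proposition \ref{prop:loop} if $L(t) \leq L_0$, and from the bound $\E(t) \leq C$ otherwise. The function $\E$ is locally absolutely continuous, and $L(t)^2 \leq -2\pi \E'(t)$ by the Cauchy--Schwarz inequality. Therefore
    \begin{equation*}
        \E^{2/(1+\varepsilon)} \leq - C \E' \quad \text{almost everywhere on } [1,\infty).
    \end{equation*}
    As long as $\E$ is positive, the derivative of $\E^{-(1-\varepsilon)/(1+\varepsilon)}$ is thus at least $1/C$. Since $(1+\varepsilon)/(1-\varepsilon) \geq 1+2\varepsilon$, we obtain $\E(t) \leq C t^{-1-2\varepsilon}$ for $t \geq 2$. Taking the geometric mean with the bound of Corollary \ref{cor:energy} gives
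    \begin{equation*}
        t \, \E(t) \leq C \osc(f)^{1/2} \, t^{-\varepsilon}, \qquad t \geq 2 .
    \end{equation*}

    Let $T = -\log(2|w|) \geq 2$. We bound length by energy on each interval $[2^j T, 2^{j+1} T]$:
    \begin{equation*}
        \int_0^{2\pi} \int_T^\infty v \, dt \, d\theta \leq \sum_{j \geq 0} \left( 2\pi \cdot 2^j T \, \E(2^j T) \right)^{1/2} \leq C \osc(f)^{1/4} T^{-\varepsilon/2} .
    \end{equation*}
    Hence some radius of $\D_{2|w|}$ avoids the punctures and has an image of length at most $C \osc(f)^{1/4} T^{-\varepsilon/2}$. As $\int_T^{T + \log 2} L(t)^2 \, dt \leq 2\pi \E(T)$, the same is true of some circle centred at $0$ with radius in $(|w|,2|w|)$. Applying the argument to $f(w + \cdot)$, we find a radius and a circle with the same properties centred at $w$. The two circles intersect, and each meets the corresponding radius. The union of the four curves therefore contains a path from $0$ to $w$, whose image has the required length.
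\end{proof}

In the opposite direction, distinct points of $\Mb$ remain a positive distance apart.

\begin{lem} \label{lem:separation}
    Let $x_j, y_j$ be sequences in a connected component of $\Mr$, converging to $p, q \in \Mb$ respectively. If $\dist(x_j,y_j) \to 0$, then $p = q$.
\end{lem}

\begin{proof}
    Join $x_j$ to $y_j$ by paths whose lengths tend to zero, and lift them horizontally. Their endpoints $A_j, A'_j$ satisfy $\|A_j - A'_j\|_{L^2} \to 0$. By \eqref{eq:transgression}, the forms $\tr(F_{A_j} \wedge F_{A_j})$ and $\tr(F_{A'_j} \wedge F_{A'_j})$ differ by the differential of a form tending to zero in $L^1$. Hence $T_p = T_q$.

    Along a subsequence, the identifications in (U3) compose to unitary isomorphisms $g_j : E_p \to E_q$ outside $S_p \cup S_q$. Their covariant derivatives with respect to $A_p$ and $A_q$ tend to zero in $L^2_{\mathrm{loc}}$. By Rellich's theorem, a further subsequence converges to a weakly parallel unitary isomorphism, which is then smooth. We conclude by (U2).
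\end{proof}

By (U1), $\Mr$ has finitely many connected components, whose closures are the irreducible components of $\Mb$. We can now state our main result.

\begin{thm} \label{thm:main}
    Let $E$ be a Hermitian bundle over a projective manifold of dimension $n \geq 2$ with a Hodge metric. Let $\N$ be a connected component of $\Mr$, endowed with the $L^2$-metric, and let $Z$ be the normalisation of its closure in $\Mb$. Then the identity of $\N$ extends to a homeomorphism from $Z$ to the metric completion $\widehat{\N}$. In particular, $\widehat{\N}$ is compact and $\N$ has finite diameter. Moreover, $\N$ has finite volume.
\end{thm}

\begin{proof}
    Let $\nu : Z \to \Mb$ be the natural finite map. Choose a resolution of singularities $\pi : Y \to Z$ which is an isomorphism over $\N$. Then $Y$ is a compact complex manifold containing $\N$ as a dense open set with analytic complement. The fibres of $\pi$ are connected, since $Z$ is normal.

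    Each point of $Y$ is the centre of a coordinate ball $B_3$ which is mapped into one of the neighbourhoods $U$ of Sect.~\ref{section:energy}. Given distinct points $y, y' \in B_1$ with $|y-y'| \leq 1/20$, consider the disc
    \begin{equation} \label{eq:line}
        f(w) = \nu \circ \pi \left( y + w \, \frac{y'-y}{|y'-y|} \right), \qquad w \in \D_2 .
    \end{equation}
    If $y, y' \in \N$, Proposition \ref{prop:distance} gives $\dist(y,y') \leq C |\log|y-y'||^{-\varepsilon/2}$. Therefore the identity of $\N$ extends to a continuous map $\phi : Y \to \widehat{\N}$. Its image is compact and dense, so $\phi$ is surjective.

    Next we show that $\phi$ is constant on each fibre $P = \pi^{-1}(z)$. Near a smooth point of the reduced space $P$, choose the coordinate ball so that $P$ is a linear subspace, and take for $U$ the neighbourhood attached to $p = \nu(z)$. Let $y, y' \in P$ be as above, and choose vectors $e_j \to 0$ such that $y + e_j$ and $y' + e_j$ lie in $\N$. The corresponding discs $f_j$ in \eqref{eq:line} converge uniformly to the constant map $p$. Since $\F$ has a limit at $p$, we have $\osc(f_j) \to 0$, and Proposition \ref{prop:distance} gives $\phi(y) = \phi(y')$. Thus $\phi$ is locally constant on the smooth locus of $P$, which is dense and has finitely many components. The set $\phi(P)$ is then finite and connected, so it is a point. Consequently $\phi$ descends to a continuous surjection $\bar\phi : Z \to \widehat{\N}$.

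    Suppose that $\bar\phi(z) = \bar\phi(z')$ with $z \neq z'$. Choose sequences $x_j \to z$ and $x'_j \to z'$ in $\N$, and join them by paths in $\N$ whose lengths tend to zero. Let $O$ be an open neighbourhood of $z$ whose closure contains neither $z'$ nor any point of $\nu^{-1}(\nu(z))$ other than $z$. For large $j$, the $j$-th path meets $\partial O$ at a point $y_j$, and we may assume that $y_j \to z'' \in \partial O$. Then $\dist(x_j,y_j) \to 0$ although $\nu(z) \neq \nu(z'')$, which contradicts Lemma \ref{lem:separation}. Hence $\bar\phi$ is a continuous bijection from a compact space to a metric space, and so it is a homeomorphism.

    Finally, on each coordinate ball $B_3$ the potential $\F$ is bounded and plurisubharmonic outside an analytic set. It extends to a bounded plurisubharmonic function, whose Monge--Amp\`ere measure has finite mass on $B_1$ by the Chern--Levine--Nirenberg inequality \cite{BT}. Covering $Y$ by finitely many balls $B_1$, we see that $\N$ has finite volume.
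\end{proof}

For surfaces, the theorem gives the conjecture of Groisser--Parker and Donaldson for Hodge metrics. There is no restriction on the fundamental group or on $b^+$, and obstructed or reducible limits are allowed. In a standard range of invariants, the normalisation does not change the underlying topological space.

\begin{cor} \label{cor:surface}
    Let $X$ be a smooth projective surface with a Hodge metric $\omega$, and let $E$ be a Hermitian bundle of rank $k \geq 2$.
    \begin{enumerate}[(i)]
        \item The smooth locus of the moduli space of irreducible instantons on $E$ has finite volume, and each of its finitely many components has finite diameter.
        \item Assume that $[\omega]$ is integral, that $k$ is coprime to $c_1(E) \cdot [\omega]$, and that $c_2(E)$ is sufficiently large in terms of $X$, $[\omega]$, $k$ and $\det E$. Then $\Mr$ is connected, and its metric completion is homeomorphic to the Uhlenbeck compactification $\Mb$.
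    \end{enumerate}
\end{cor}

\begin{proof}
    Only (ii) needs an argument. Under these assumptions, the Gieseker moduli space $\M^G$ with fixed determinant consists of slope-stable sheaves. It is irreducible and normal, and the locally free sheaves are dense in it \cite[Ch.~9]{HL}. Sending a sheaf $\mathcal{S}$ to its double dual, together with the zero-cycle of $\mathcal{S}^{**}/\mathcal{S}$, defines a continuous surjection $\M^G \to \Mb$ \cite{Li,Mor,GSTW}. Its fibres are images of products of punctual Quot schemes, which are connected \cite{EL}. As $\M^G$ is normal, this map is holomorphic and factors through a surjection onto $Z$. The fibres of $\nu$ are therefore finite and connected, so $\nu$ is a homeomorphism.
\end{proof}

Let us close with some comments on the hypotheses. The estimates for $H$ and $\beta$ in Sect.~\ref{section:loops} only use the K\"ahler condition. Rationality of $[\omega]$ enters through the curve $\Sigma$ and through the complex structure of $\Mb$, and it would be natural to look for substitutes on a general compact K\"ahler manifold. For a non-K\"ahler metric on a $4$-manifold there are no holomorphic discs to work with, and we do not know whether the conjecture holds without genericity assumptions. We have also not treated structure groups other than the unitary ones. Lastly, our logarithmic modulus of continuity is probably not optimal, and one may ask whether the map $\phi : Y \to \widehat{\N}$ is always H\"older continuous.

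\end{document}
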